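\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym,theorem}
\newcommand{\Spec}{\mathop{\mathrm{Spec}}\nolimits}
\newcommand{\ind}{\mathop{\mathrm{ind}}\nolimits}
\newcommand{\hgt}{\mathop{\mathrm{ht}}\nolimits}
\newcommand{\gr}{\mathop{\mathrm{gr}}\nolimits}
\newcommand{\Sym}{\mathop{\mathrm{Sym}}\nolimits}
\newcommand{\End}{\mathop{\mathrm{End}}\nolimits}
\newcommand{\st}{\mathrm{St}}
\newcommand{\even}{{\mathrm{even}}}
\newcommand{\GL}{\mathit{GL}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{{\mathbb G_a}}
\newcommand{\Gm}{{\mathbb G_m}}
\newcommand{\A}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\qed}{\unskip\nobreak\hfill\hbox{ $\Box$}}

\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\theorembodyfont{\normalfont}
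\newtheorem{Remark}[subsection]{Remark}
\newtheorem{Definition}[subsection]{Definition}

\begin{document}
\title{Cohomological finite generation by way of jets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\sloppy

\begin{abstract}
We give a short proof of van der Kallen's theorem that the cohomology of
$\SL_n$ with coefficients in a Grosshans graded ring $\gr A$ is finitely
generated. The proof works in every characteristic, and it also yields the
theorem of Touz\'e and van der Kallen, in which $\gr A$ is replaced by $A$
and $\SL_n$ by any reductive group. We use neither functor cohomology nor
the finite generation theorem of Friedlander and Suslin. The latter comes
out as a consequence.
\end{abstract}

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$, and $G$ an
affine group scheme over $k$. By a \emph{$G$-algebra} we always mean a
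finitely generated commutative $k$-algebra with a rational action of $G$ by
automorphisms. When $G$ is reductive, the invariants of a $G$-algebra $A$
are finitely generated, by Haboush and Nagata. In \cite{vdK} van der Kallen
asked for the same conclusion with $A^G$ replaced by $H^*(G,A)$.

He gave two positive answers. One concerns the graded ring $\gr A$ to which
Grosshans degenerates $A$. It was proved in \cite{vdK} when $n<6$ or
$p>2^n$, and by Srinivas and van der Kallen \cite{SvdK} in general.

\begin{Theorem}\label{graded}
For all $n$ and $p$, and every $\SL_n$-algebra $A$, the $k$-algebra
$H^*(\SL_n,\gr A)$ is finitely generated.
\end{Theorem}

The other answer in \cite{vdK} is the case $G=\SL_2$ of the next theorem,
which is due to Touz\'e and van der Kallen \cite{TvdK}.

\begin{Theorem}\label{CFG}
If $G$ is reductive and $A$ is a $G$-algebra, then the $k$-algebra
$H^*(G,A)$ is finitely generated.
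\end{Theorem}

Our purpose is to give one short proof of both theorems. The existing
proofs, surveyed in \cite{GP}, have three substantial ingredients. The first
is the theorem of Friedlander and Suslin \cite{FS} on the cohomology of the
Frobenius kernels $G_r$, which rests on Ext computations for strict
polynomial functors. The second is a finiteness theorem for modules over an
algebra with good filtration. In \cite{vdK} it is obtained for certain
polynomial rings, whence the condition on $p$. In \cite{SvdK} it is obtained
by resolving the diagonal in products of Grassmannians. These two
ingredients are needed already for Theorem \ref{graded}. For Theorem
\ref{CFG} one adds the universal classes of Touz\'e \cite{T1}, \cite{T2},
which are constructed in bifunctor cohomology.

We assume none of the three. The second is proved in section \ref{good} by
noetherian induction and Kempf vanishing. The other two are replaced by
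Proposition \ref{classes}, which involves only the first Frobenius kernel.
The point is that the functions on the jet group $\GL_n(k[s]/s^p)$, with the
derivation coming from $d/ds$, provide a complex that computes
$H^*(G_1,M)$. This complex is visibly finite over a ring of $p$th powers.
It also carries a spare action of $G$, and with the Steinberg module one
turns that action into a lift of the relevant classes from $G_1$ to $G$.
No cohomology class has to be identified or shown to be nonzero.

Several ideas are borrowed. The degeneration to $\gr A$, followed by
untwisting, is the plan of \cite{vdK}. The use of permanent cycles goes back
to Evens \cite{Evens}, and an induction over Frobenius kernels occurs in the
second proof in \cite{TvdK}. Our jet algebra is a localization of a
$p$-complex of Troesch \cite{Troesch}. The closest precedent for section
\ref{jets} is \cite{T2}, where Touz\'e, following Cha{\l}upnik \cite{Ch},
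combines Troesch complexes with the injectivity of Frobenius twist on
cohomology \cite{CPS}. Lemma \ref{steinberg} is a variant of the usual proof
of that injectivity. The functor behind it is known as Frobenius contraction
\cite{GK}.

\section{Recollections}
Until \ref{other} we take $G=\GL_n$. Let $T$ be the diagonal torus, $B$ the
lower triangular Borel subgroup, and $U$ the upper unitriangular group. The
roots of $U$ are positive. If $A$ is a $G$-algebra, an \emph{$AG$-module} is
a finitely generated $A$-module with a compatible rational action of $G$.
The dual of a vector space $V$ is $V^\#$. We use freely the generalities on
induction and cohomology in \cite[I 3--6]{Jantzen}, and the cup product
pairings of Hochschild--Serre spectral sequences, cf.~\cite[Ch.~3]{Benson}.
The other results that we quote are listed now.

\subsection{Invariant theory}\label{inv}
For any reductive group $G$, any $G$-algebra $A$ and any $AG$-module $M$,
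the algebra $A^G$ is finitely generated and $M^G$ is finite over it. If
$A\to A'$ is a surjection of $G$-algebras, each $x\in A'^G$ has a power that
lifts to $A^G$. See \cite{Nagata}, \cite[II 10.7]{Jantzen},
\cite[Thm.~16.9]{Gbook}. The exponent may be taken to be a power of $p$.
Indeed, adjoin an invariant variable $z$ and lift some $(z+x)^N$. If $p^a$
is the largest power of $p$ dividing $N$, the coefficient of $z^{N-p^a}$ is
a nonzero scalar multiple of $x^{p^a}$.

\subsection{Good filtrations}\label{gf}
For dominant $\lambda$ put $\nabla(\lambda)=\ind_B^G\lambda$. By Kempf the
higher derived functors of $\ind_B^G$ vanish on such $\lambda$
\cite[II 4.5]{Jantzen}. A good filtration is an exhaustive ascending
filtration whose layers are direct sums of modules $\nabla(\lambda)$. The
regular representation $k[G]$ has one, and the class of modules with good
filtration is closed under tensor products \cite[II 4.20, 4.21]{Jantzen}.
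The algebra $k[\gl_n]$ has a good filtration for the conjugation action
\cite[4.3]{AJ}.

\subsection{Frobenius}\label{frob}
Let $F:G\to G$ raise matrix entries to the power $p$. Its kernel is $G_1$,
and $F$ identifies $G/G_1$ with $G$. The Steinberg module
$\st=\nabla((p-1)(n-1,\dots,1,0))$ is simple and injective as a $G_1$-module
\cite[II 3.18, 10.2]{Jantzen}.

We write $M^{(r)}$ for the pull back of a $G$-module $M$ along $F^r$. A
$G$-algebra $R$ is finite over its subalgebra $R^{p^r}$ of $p^r$th powers.
The map $x\mapsto x^{p^r}$ is a surjection of $G$-algebras
$\tilde R^{(r)}\to R^{p^r}$, where $\tilde R$ is the base change of $R$ along
the automorphism $a\mapsto a^{p^r}$ of $k$. If $R$ has a good filtration, so
has $\tilde R$. As $R^p\subseteq R^{G_1}$, the algebra $R^{G_1}$ is finitely
generated and $R$ is finite over it.

\subsection{The Grosshans filtration}\label{grosshans}
Put $\hgt(\lambda)=\sum_{\alpha>0}\langle\lambda,\alpha^\vee\rangle$. This is
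nonnegative on dominant weights and positive on positive roots. For a
$G$-algebra $A$, let $A_{\le i}$ be the largest $G$-submodule whose weights
have height at most $i$. Put
$$\A=\bigoplus_{i\ge0}t^iA_{\le i}\subseteq A[t],\qquad
\gr A=\A/t\A=\bigoplus_{i\geq0}A_{\le i}/A_{\le i-1}.$$
The same definitions apply to $\SL_n$. Grosshans \cite{Gcontr},
\cite[\S\S15--16]{Gbook} proves that $A^U$ and $\gr A$, and hence $\A$, are
finitely generated. He also proves that if $A$ has a good filtration, there
is a natural isomorphism of graded $G$-algebras $\gr A\cong\ind_B^GA^U$.
Here $A^U$ is graded by height, and $B$ acts on it through $T$. In this case
$(\gr A)^G=A^G$.

To return from an associated graded module we use the following remark. Let
$M$ be the union of $G$-submodules $M_0\subseteq M_1\subseteq\cdots$, and put
$\cM=\bigoplus_it^iM_i\subseteq M[t]$. Then
\begin{equation}\label{rees}
H^*(G,\cM)/tH^*(G,\cM)\hookrightarrow H^*(G,\cM/t\cM),\qquad
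H^*(G,\cM)\twoheadrightarrow H^*(G,M).
\end{equation}
The first map is injective by the long exact sequence for multiplication by
$t$. The second, given by $t\mapsto1$, is onto because cohomology commutes
with direct limits.

\begin{Definition}
A $G$-algebra $C$ \emph{has level $r$} if there is a finite homomorphism of
$G$-algebras $R^{(r)}\to C$, where $R$ has a good filtration. We do not ask
that $r$ be minimal.
\end{Definition}

The next lemma is essentially due to Mathieu \cite{Mathieu}. We derive it
from invariant theory, compare \cite{FvdK}.

\begin{Lemma}\label{level}
For every $G$-algebra $A$ there is an $r$ such that $\gr A$ has level $r$.
\end{Lemma}

\paragraph{Proof}
Form $\mathcal V=\bigoplus_it^ik[G]_{\le i}$ and $\gr k[G]$ for the action by
left translation. Right translation acts on both. In this proof
$(-\otimes A)^G$ refers to the right translation action on the first factor,
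and it is a $G$-module by left translation. Evaluation at $1$ identifies
$(k[G]\otimes A)^G$ with $A$, and so $(k[G]_{\le i}\otimes A)^G$ with
$A_{\le i}$. Thus the surjection $\mathcal V\to\gr k[G]$ gives a map of
$G$-algebras
$$\A=(\mathcal V\otimes A)^G\longrightarrow R:=(\gr k[G]\otimes A)^G$$
with kernel $(t\mathcal V\otimes A)^G=t\A$. So $\gr A\subseteq R$. From
$\gr k[G]=\ind_B^Gk[G]^U$ we get $R=\ind_B^GA^U$, which has a good
filtration. By \ref{inv}, $R$ has finitely many generators and for large $r$
their $p^r$th powers lie in $\gr A$. Then
$R^{p^r}\subseteq\gr A\subseteq R$, and \ref{frob} applies.\qed

\section{Algebras with good filtration}\label{good}
We begin with level zero. The result is that of \cite{SvdK}.

\begin{Proposition}\label{levelzero}
If the $G$-algebra $R$ has a good filtration and $M$ is an $RG$-module, then
$H^*(G,M)=\bigoplus_iH^i(G,M)$ is a finite $R^G$-module.
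\end{Proposition}

The main case is the following. Its proof is a d\'evissage along a collapsing
map in the sense of Kempf \cite{Kempf}.

\begin{Lemma}\label{induced}
The proposition holds if $R=\ind_B^GS$, where $S$ is a $T$-algebra all of
whose weights are dominant.
\end{Lemma}

\paragraph{Proof}
We have $R\subseteq k[G]\otimes S$. Evaluation at $1$ is a $B$-equivariant
surjection $\varepsilon:R\to S$, which identifies $R^G$ with $S^T$. Call an
$RG$-module \emph{small} if its cohomology is finite over $R^G$. If two terms
of a short exact sequence are small, so is the third.

A $T$-stable ideal $I$ is a direct summand of the $B$-module $S$, so
$R/\ind_B^GI=\ind_B^G(S/I)$. By noetherian induction we may thus assume that
$RG$-modules killed by $\ind_B^GI$ are small whenever $I\ne0$. We may also
assume $S\neq0$. If $S$ is not a domain, there are nonzero weight vectors
$a$, $b$ with $ab=0$. Then $\ind_B^G(aS)\cdot\ind_B^G(bS)=0$, and $M$ is an
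extension of two small modules. So let $S$ be a domain. Then $R$ is one too.

\emph{Torsion $RG$-modules are small.} Through $\varepsilon$ we view
$Z=\Spec S$ as a closed $B$-stable subvariety of $X=\Spec R$. The comorphism
of the action map $G\times Z\to X$ is the inclusion
$R\subseteq k[G]\otimes S$, so $GZ$ is dense. It is closed because $G/B$ is
complete. Hence $X=GZ$. Let $\mathfrak a\ne0$ be the annihilator of a torsion
module, and put $I=\varepsilon(\mathfrak a)$. As $\mathfrak a$ is $G$-stable,
its zero set is $GZ'$, where $Z'$ is the zero set of $I$ in $Z$. In
particular $I\ne0$. The ideal $\ind_B^GI\subseteq k[G]\otimes I$ vanishes on
$GZ'$, so a power of it lies in $\mathfrak a$. Thus the module has a finite
filtration with small layers.

\emph{For $N=S\otimes_RM$ the $S^T$-module $H^*(B,N)$ is finite.} Let $U^-$
be the unipotent radical of $B$, and $\mathfrak m$ the augmentation ideal of
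$k[U^-]$. We compute $H^*(B,N)=H^*(U^-,N)^T$ with the normalized Hochschild
complex $(N\otimes\bigoplus_i\mathfrak m^{\otimes i})^T$. The generators of
$\mathfrak m$ have positive height, so for any $c$ the part of
$\bigoplus_i\mathfrak m^{\otimes i}$ of height at most $c$ is finite
dimensional. The heights of the weights of $N$ are bounded below, and each
weight space of $N$ is finite over $S^T$. So the whole complex is finite
over $S^T$.

\emph{$M$ is small.} Let $\cL$ denote the exact functor taking a $B$-module
to its associated sheaf on $G/B$. By the tensor identity
$\cL(N)=\cL(S)\otimes_RM$. This is a quotient of
$\mathcal O_{G/B}\otimes M$, so it is coherent on $G/B\times\Spec R$. Hence
the $M^j=H^j(G/B,\cL(N))$ are $RG$-modules, zero for $j>\dim G/B$. Let $L$ be
the fraction field of $R$. Since $L$ and $M\otimes_RL$ are flat over $R$,
$$M^j\otimes_RL=H^j(G/B,\cL(S))\otimes_R(M\otimes_RL).$$
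By Kempf vanishing this is zero for $j>0$, and for $j=0$ it is
$M\otimes_RL$. So the $M^j$ with $j>0$ are torsion modules, as are the kernel
and cokernel of the natural map $M\to M^0$. All these are small. In the
spectral sequence of $R^G$-modules \cite[I 4.5]{Jantzen}
$$H^i(G,M^j)\Rightarrow H^{i+j}(B,N),$$
the abutment and the sum of the rows with $j>0$ are finite. Then the bottom
row is finite too. So $M^0$ is small, and therefore so is $M$.\qed

\subsection{Proof of Proposition \ref{levelzero}}
We pass to an associated graded module, cf.~\cite{vdKgfd}. Choose a finite
dimensional $G$-submodule $V$ that generates $M$, and put
$\cM=\bigoplus_it^iR_{\le i}V$. Then $\cM/t\cM$ is a finite module over
$\gr R=\ind_B^GR^U$. By the lemma and (\ref{rees}),
$H^*(G,\cM)/tH^*(G,\cM)$ is finite over $R^G$. Take generators homogeneous in
$t$ and lift them. By induction on the degree in $t$, the lifts generate
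$H^*(G,\cM)$ over $R^G[t]$. Now put $t=1$ and use (\ref{rees}) again.\qed

\section{Jets}\label{jets}
Let $\alpha_p$ be the first Frobenius kernel of $\Ga$. An $\alpha_p$-module
is a vector space with an operator $\partial$ such that $\partial^p=0$. On
tensor products $\partial$ acts by the Leibniz rule. We call a module
\emph{free} if it is free over $k[\partial]/\partial^p$. Direct summands of
free modules are free, and so is the tensor product of a free module with any
module.

Put $K=\alpha_p\rtimes\Gm$, so that a $K$-module is a $\Z$-graded
$\alpha_p$-module $N$ with $\partial$ of degree one. The periodic resolution
of $k$ shows that $H^*(K,N)=H^*(\alpha_p,N)^\Gm$ is the cohomology of
\begin{equation}\label{periodic}
N_0\xrightarrow{\partial}N_1\xrightarrow{\partial^{p-1}}N_p
\xrightarrow{\partial}N_{p+1}\xrightarrow{\partial^{p-1}}N_{2p}\to\cdots.
\end{equation}
If $v\in N_{pm}$ and $\partial v=0$, we write $[v]$ for its class in
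$H^{2m}(K,N)$. It equals $u^m\cup v$, where $u\in H^2(\alpha_p,k)$ is the
periodicity class. So for any $K$-module $N'$, cup product with $[v]$ is
induced on the complexes (\ref{periodic}) by the map $N'\to N\otimes N'$,
$w\mapsto v\otimes w$.

\subsection{The jet algebra}
Let $J$ be the coordinate ring of the variety of invertible $n\times n$
matrices
$$x=x_0+x_1s+\dots+x_{p-1}s^{p-1}$$
over $k[s]/s^p$. It is the polynomial ring in the entries of the $x_i$, with
$\det x_0$ inverted. Give the entries of $x_i$ degree $i$, and define a
derivation entrywise by $\partial x_i=(i+1)x_{i+1}$ for $i<p-1$ and
$\partial x_{p-1}=0$. This is an action of $K$ on $J$. It commutes with the
action of $G\times G$ given by $((g,h)f)(x)=f(g^{-1}xh)$. We call the two
factors $G'$ and $G''$. Note that $J_0=k[G]$.

\begin{Lemma}[Troesch]\label{troesch}
$J^K=k[G]^p=k[G/G_1]$, and $H^i(K,J)=0$ for $i>0$.
\end{Lemma}

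\paragraph{Proof}
We argue as Almkvist and Fossum \cite{AF} do for the cyclic group of order
$p$. Let $z$ be an entry of $x_0$. The corresponding entries of all the $x_i$
span a free module $W$ of rank one, generated by $z$. For $d\ge1$ we have the
exact Koszul complex
$$0\to\wedge^pW\otimes\Sym^{d-p}W\to\cdots\to W\otimes\Sym^{d-1}W
\to\Sym^dW\to0,$$
where negative symmetric powers are zero and $\wedge^pW\cong k$ as an
$\alpha_p$-module. The $p-1$ middle terms are free, since $\wedge^iW$ is a
summand of $W^{\otimes i}$ for $0<i<p$. Up to free summands, taking a syzygy
replaces a Jordan block of size $a<p$ by one of size $p-a$. Doing so $p-1$
times changes nothing, also when $p=2$. So $\Sym^dW$ and $\Sym^{d-p}W$ have
the same nonfree blocks.

Thus $\Sym^dW$ is free if $p\nmid d$. If $p\mid d$, it has just one nonfree
block, of size one. In that case it is the direct sum of the submodule $kz^d$
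and the part of positive degree, which must therefore be free. So the
$K$-module $\Sym^*W$ is the direct sum of $k[z^p]$ and a free module.

Tensor these decompositions over the $n^2$ entries. On a free module living
in nonnegative degrees the complex (\ref{periodic}) is exact, also at $N_0$.
So the polynomial ring in the entries of the $x_i$ has no higher
$K$-cohomology, and its invariants are the $p$th powers of the polynomials in
$x_0$. Finally invert the invariant $(\det x_0)^p$.\qed

\subsection{Cohomology of the Frobenius kernel}\label{model}
Let $Q\subseteq J$ be the graded polynomial ring in the entries of the
matrices $y_i=x_ix_0^{-1}$, $0<i<p$. Then $J=Q\otimes k[G]$, with $G''$
acting on $k[G]$ only. So $J$ is an injective $G''$-module and $Q=J^{G''}$.
The group $G'$ conjugates the $y_i$. We use this action to view $Q$ as a
$G$-algebra. It has a good filtration by \ref{gf}. As it is a polynomial ring
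defined over $\mathbb F_p$, we may identify $Q^{(r)}$ with $Q^{p^r}$.

Let $M$ be a $G$-module, viewed as a $G''$-module. We have isomorphisms
\begin{equation}\label{chain}
\begin{split}
H^*(K,(J\otimes M)^{G''})&\xrightarrow{\ \sim\ }H^*(K\times G'',J\otimes M)\\
&\xleftarrow{\ \sim\ }H^*(G'',k[G/G_1]\otimes M)
\xrightarrow{\ \sim\ }H^*(G_1,M).
\end{split}
\end{equation}
The first two are inflation maps. They are bijective because $J\otimes M$ is
$G''$-injective and by Lemma \ref{troesch}, respectively. The third is
Shapiro's isomorphism, given by restriction to $G_1$ and evaluation at $1$.
All three respect cup products.

The $p$th powers in $Q$ are killed by $\partial$. So for $M=k$ we obtain an
algebra homomorphism
$$\phi:Q^p\to H^\even(K,Q)\cong H^\even(G_1,k),\qquad v\mapsto[v].$$
Let $V_m$ be the part of $Q^p$ of degree $pm$. It is a finite dimensional
$G$-module on which $G_1$ acts trivially. We regard the restriction of $\phi$
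to $V_m$ as a class $\phi_m\in H^{2m}(G_1,V_m^\#)$.

\begin{Proposition}\label{classes}
\begin{enumerate}
\item Let $C$ be a $G$-algebra on which $G_1$ acts trivially, and $M$ a
$CG$-module. Then $\phi$ makes $H^*(G_1,M)$ a finite $Q^p\otimes C$-module.
\item Each $\phi_m$ is the restriction of a class $c_m\in H^{2m}(G,V_m^\#)$.
In particular $\phi$ is $G$-equivariant.
\end{enumerate}
\end{Proposition}

The first part is a form of the classical finite generation theorem for
restricted Lie algebras, cf.~\cite{FP}. For the second part we need a lemma.

\begin{Lemma}\label{steinberg}
Let $N$ be a module for $G'/G'_1\times G''$. For each
$a\in H^i(G'\times G'',N)$ there is a class
$b\in H^i(G'/G'_1\times G'',N)$ with the same restriction to $G''$.
\end{Lemma}

\paragraph{Proof}
Let $G'$ act on $D=\End_k(\st)$ as usual, and let $G''$ act trivially. By
\ref{frob}, $D$ is $G'_1$-injective and $D^{G'_1}=k\cdot1$. So inflation
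gives an isomorphism
$$H^i(G'/G'_1\times G'',N)\xrightarrow{\ \sim\ }H^i(G'\times G'',D\otimes N).$$
Let $b$ map to $1\otimes a$. Restricting to $G''$, we get
$1\otimes b|_{G''}=1\otimes a|_{G''}$ in
$H^i(G'',D\otimes N)=D\otimes H^i(G'',N)$.\qed

\subsection{Proof of Proposition \ref{classes}}
1. Evaluation at $1$ identifies
$N=(J\otimes M)^{G''}=Q\otimes(k[G]\otimes M)^{G''}$ with $Q\otimes M$, as a
graded module over $(J\otimes C)^{G''}=Q\otimes C$. As $G_1$ acts trivially
on $C$, the subring $1\otimes C$ equals $(k[G/G_1]\otimes C)^{G''}$. So it is
killed by $\partial$, and (\ref{chain}) takes $1\otimes c$ to
$c\in H^0(G_1,C)$. Thus $\partial$ acts $Q^p\otimes C$-linearly on $N$. By
(\ref{periodic}) and (\ref{chain}), the $Q^p\otimes C$-module $H^*(G_1,M)$ is
a subquotient of $Q\otimes M$, which is noetherian.

2. Write $V=V_m$. Let $G'$ act on $V^\#$ as usual, and let $K\times G''$ act
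trivially on it. The inclusion $V\subseteq J$ is an element $\iota$ of
$(J\otimes V^\#)^{G'\times G''}$ of degree $pm$, with $\partial\iota=0$. Put
$N=k[G/G_1]\otimes V^\#$. Inflating $[\iota]$ gives a class
$$a\in H^{2m}(K\times G'\times G'',J\otimes V^\#)
\cong H^{2m}(G'\times G'',N),$$
where we used Lemma \ref{troesch}. By the definition of $\phi$, restricting
$a$ to $G''_1$ and evaluating at $1$ gives $\phi_m$. As $G'_1$ acts trivially
on $N$, Lemma \ref{steinberg} provides a class
$b\in H^{2m}(G'/G'_1\times G'',N)$ with this same property.

Now consider the diagonal map $\delta:G\to G'/G'_1\times G''$. Evaluation at
$1$ is a map of $G$-modules $\delta^*N\to V^\#$. Let $c_m$ be the image of
$\delta^*b$ under it. On $G_1$ the map $\delta$ is just the inclusion of
$1\times G''_1$. So $c_m$ restricts to $\phi_m$.\qed

\begin{Remark}
Keeping only the variables $y_1$, one gets from $c_m$ a class in
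$H^{2m}(G,\Gamma^m(\gl_n^{(1)}))$, where $\Gamma^m$ is the divided power.
That is where the classes $c[m]$ of \cite{vdK} and \cite{T1} live. We have no
need to compare them.
\end{Remark}

\section{Proof of Theorems \ref{graded} and \ref{CFG}}
A cohomology module will be called \emph{noetherian} if the ascending chain
condition holds for its submodules that are graded by cohomological degree.

\begin{Proposition}\label{untwist}
Let $A\to C$ be a finite homomorphism of $G$-algebras, where $C$ has level
$r$. If $M$ is a $CG$-module, then $H^*(G,M)$ is noetherian over $H^*(G,A)$.
\end{Proposition}

\paragraph{Proof}
Let $C$ be finite over $R^{(r)}$, where $R$ has a good filtration. We use
induction on $r$. If $r=0$, then by Proposition \ref{levelzero} $H^*(G,M)$ is
finite over $R^G$, hence over $C^G$, hence over the noetherian ring $A^G$, by
\ref{inv}.

Let $r\ge1$. The group $G/G_1\cong G$ acts on
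$$A'=Q^p\otimes A^{G_1},\qquad C'=Q^p\otimes C^{G_1},\qquad M'=H^*(G_1,M).$$
By \ref{frob} the map $A'\to C'$ is finite and $M$ is finite over $C^{G_1}$.
So by Proposition \ref{classes} $M'$ is a finite $C'$-module with compatible
action. Further $C'$ is finite over
$Q^{p^r}\otimes R^{(r)}=(Q\otimes R)^{(r)}$, and $Q\otimes R$ has a good
filtration. So $C'$ has level $r-1$ for $G/G_1$. Consider the spectral
sequence
$$E_2^{ij}(M)=H^i(G/G_1,H^j(G_1,M))\Rightarrow H^{i+j}(G,M).$$
By induction $E_2(M)$ is noetherian over $\Lambda=H^*(G/G_1,A')$. This ring
acts through the map $\Lambda\to E_2(A)$ induced by $\phi$.

The image of this map consists of permanent cycles. Indeed $\Lambda$ is the
sum of the groups
$$H^i(G/G_1,V_m\otimes A^{G_1})=E_2^{i0}(V_m\otimes A).$$
An element $x$ of such a group is a permanent cycle, as it lies in the bottom
row. So is $\phi_m\in E_2^{0,2m}(V_m^\#)$, as it is the restriction of $c_m$.
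The image of $x$ in $E_2(A)$ is the product of these two under the pairing
$V_m^\#\otimes(V_m\otimes A)\to A$.

It follows that $E_\infty(M)$ is a subquotient of the $\Lambda$-module
$E_2(M)$, and that $\Lambda$ acts on it through $E_\infty(A)$. An ascending
chain of graded $H^*(G,A)$-submodules of $H^*(G,M)$ gives a chain of bigraded
$E_\infty(A)$-submodules of $E_\infty(M)$, which must therefore become
stationary. As the filtration of each $H^i(G,M)$ is finite, the original
chain becomes stationary too.\qed

\subsection{From the special fibre to the general fibre}\label{general}
Let $A$ be any $G$-algebra. By Lemma \ref{level} the proposition applies to
the surjection $\A\to\gr A$. So $H^*(G,\gr A)$ is noetherian over
$H=H^*(G,\A)$. By (\ref{rees}) the same holds for $H/tH$. Hence in the graded
commutative ring $H/tH$ the ideal of elements of positive cohomological
degree is finitely generated. The part of cohomological degree zero is a
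quotient of the finitely generated algebra $\A^G$. So $H/tH$ is a finitely
generated $k$-algebra.

Take generators homogeneous in $t$ and lift them to $H$. Together with $t$
the lifts generate $H$, by induction on the degree in $t$. By (\ref{rees})
the algebra $H^*(G,A)$ is a quotient of $H$. This proves Theorem \ref{CFG}
for $\GL_n$.

\subsection{End of the proofs}\label{other}
Now let $G$ be any reductive group and $A$ a $G$-algebra. We make the usual
transfer. Embed $G$ in some $\GL_n$. Then $\GL_n/G$ is affine
\cite{Richardson}, so induction is exact, and
$$H^*(G,A)\cong H^*(\GL_n,(k[\GL_n]\otimes A)^G)$$
as algebras \cite[I 4.6, 5.13]{Jantzen}. The coefficient algebra on the right
is finitely generated by \ref{inv}. So Theorem \ref{CFG} follows from
\ref{general}. Applying it to $\SL_n$ and the finitely generated algebra
$\gr A$ gives Theorem \ref{graded}.\qed

\begin{Remark}
In \cite{vdK} the ring $\gr A$ is described by means of the dominance order.
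As noted in \cite[\S8]{SvdK}, this does not always give the ring of
Grosshans. Theorem \ref{graded} holds with either reading. Both rings have
$A^U$ as their ring of $U$-invariants, so both are finitely generated
\cite[Thm.~9]{Gcontr}, and Theorem \ref{CFG} applies.
\end{Remark}

\begin{Remark}
The argument in \ref{other} also applies to a finite group scheme $G$, since
then too $\GL_n/G$ is affine and invariants are finitely generated. So we
recover finite generation of $H^*(G,A)$ for finite groups \cite{Evens} and
finite group schemes \cite{FS} over $k$.
\end{Remark}

\end{document}
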